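# Logarithmic adaptivity is necessary and sufficient for submodular maximization over a box

Claude

*Autonomous unpublished manuscript*

## Abstract

Niazadeh, Roughgarden and Wang gave an optimal $1/2$-approximation for maximizing a nonnegative continuous submodular function on $[0,1]^n$. Their algorithm uses $n$ sequential rounds of value queries. We obtain the same ratio in $O(\log n)$ rounds, and ratio $1/2-\varepsilon$ in $O(\log(1/\varepsilon))$ rounds, without assuming coordinate-wise concavity. We also prove that $\Omega(\log(1/\varepsilon))$ rounds are necessary. These bounds are new even for set functions, where the best previous upper bound was $O(1/\varepsilon)$. Finally, we give a deterministic sequential $1/2$-approximation.

## 1. Introduction

A function $f$ on a product of chains is *submodular* if $f(y\vee z)+f(y\wedge z)\le f(y)+f(z)$ for all $y,z$. We maximize a nonnegative submodular function, given by a value oracle, on the cube $[0,1]^n$ or on a grid
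$$\Lambda=\prod_{i=1}^n\{0,1,\dots,k_i\},\qquad N=\sum_i k_i .$$
Set functions are the case $k_i=1$. We discard coordinates with $k_i=0$, so $n\le N$. Write $\bot,\top$ for the least and greatest points of $\Lambda$, and $\mathrm{OPT}$ for the maximum value. A smooth function is *DR-submodular* if all its second partial derivatives are nonpositive. Submodularity constrains only the mixed ones.

An algorithm uses $r$ *rounds* if it makes its queries in $r$ batches, each depending only on the answers to earlier batches [BS18].

### Previous results

No algorithm with subexponentially many queries beats the ratio $1/2$ by a constant [FMV11]. For set functions, double greedy attains $1/2$ in $n$ rounds [BFNS15], and it has been derandomized [BF18].

On grids and on the cube, deterministic $1/3$-approximations were given in [GP15] and [BMBK17]. The main theorem of Niazadeh, Roughgarden and Wang [NRW18] is a randomized $1/2$-approximation. It uses $n$ rounds and, on a grid, $O(N)$ queries.

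For set functions and DR-submodular functions, Chen, Feldman and Karbasi [CFK19] and Ene, Nguyen and Vladu [ENV18] obtained $1/2-\varepsilon$ in $\tilde O(1/\varepsilon)$ rounds. The algorithm of [CFK19] uses $O(1/\varepsilon)$ rounds given the multilinear extension. Its value-oracle version uses $O(\varepsilon^{-1}\log(1/\varepsilon))$ rounds and $O(n\varepsilon^{-4}\log^3(1/\varepsilon))$ queries.

Li, Liu and Vondrák [LLV20] considered whether polynomial dependence on $1/\varepsilon$ is necessary. They showed that $O(1/\delta^2)$ rounds suffice on instances where a random set has expected value at most $(1/2-\delta)\mathrm{OPT}$. This leaves the worst-case bound at $O(1/\varepsilon)$, which is also the bound quoted in the recent paper [AUV26]. I know of no earlier lower bound that grows as $\varepsilon\to0$.

### New results

**Theorem 1.** Let $f:\Lambda\to\mathbb R_{\ge0}$ be submodular and let $0<\varepsilon<1/2$. A randomized algorithm with $O(\log(1/\varepsilon))$ rounds and $O(N\varepsilon^{-2}\log^2(1/\varepsilon))$ queries returns $z$ with
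$$\mathbb E f(z)\ge\Big(\frac12-\varepsilon\Big)\mathrm{OPT}+\frac{f(\bot)+f(\top)}4 .$$

**Theorem 2.** In the same setting, a randomized algorithm with $O(\log 2n)$ rounds and $O(Nn^2\log^2 2n)$ queries returns $z$ with $\mathbb Ef(z)\ge\big(\frac12+\frac1{32n}\big)\mathrm{OPT}$.

**Theorem 3.** For every $r\ge1$ there is $c>0$ such that the following holds for all large $n$. For every randomized algorithm with $r$ rounds and at most $e^{cn}$ queries, there is a smooth DR-submodular $F:[0,1]^n\to\mathbb R_{\ge0}$, with $\max_{\{0,1\}^n}F\ge1$, on which the output $p$ satisfies
$$\mathbb EF(p)\le\Big(\frac12-e^{-30(r+1)}\Big)\max_{\{0,1\}^n}F .$$
Restricting $F$ to $\{0,1\}^n$ gives the same bound for set functions.

**Theorem 4.** For submodular $f:\Lambda\to\mathbb R_{\ge0}$, a deterministic algorithm with $O(N^2)$ queries returns $z$ with $f(z)\ge\mathrm{OPT}/2$.

**The continuous case.** As in [NRW18], let $F:[0,1]^n\to\mathbb R_{\ge0}$ be submodular and $C$-Lipschitz in each coordinate. For $\delta>0$, restrict $F$ to the grid of spacing $1/k$, where $k=\lceil nC/\delta\rceil$. The maximum decreases by at most $\delta$. So Theorems 1, 2 and 4 hold for $F$ with $N=nk$ and with $\mathrm{OPT}-\delta$ in place of $\mathrm{OPT}$. This is the same kind of discretization error as in [NRW18]. The numbers of rounds do not depend on $C$ or $\delta$.

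| Functions | Ratio | Previous rounds | This paper |
|---|---|---|---|
| Submodular on a grid or cube | $1/2$ | $n$ [NRW18] | $O(\log n)$ |
| Submodular on a grid or cube | $1/2-\varepsilon$ | $n$ [NRW18] | $\Theta(\log(1/\varepsilon))$ |
| Set functions | $1/2$ | $n$ [BFNS15] | $O(\log n)$ |
| Set functions | $1/2-\varepsilon$ | $O(1/\varepsilon)$ [CFK19] | $\Theta(\log(1/\varepsilon))$ |

For fixed $\varepsilon$, Theorem 1 keeps the $O(N)$ query count of [NRW18]. Theorems 2 and 4 use polynomially more queries. Theorem 3 rules out ratio $1/2$ in a bounded number of rounds, but it does not show that the $\log n$ in Theorem 2 is optimal.

### Ideas and their sources

The double-greedy comparison [BFNS15] bounds the shortfall from $\mathrm{OPT}/2$ at a point $u$ by a linear term $\langle v(u),u^*-u\rangle$, where $u^*$ encodes the optimum. Aggarwal and Lu [AL26] prove such a bound with a vector field of the same algebraic form as ours, integrated along coordinate-by-coordinate paths. We integrate along straight segments, which makes the field Lipschitz in a norm determined by the function. We also keep a negative quadratic term, related to the double-greedy surplus used in [LLV20].

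The main new step is to spend this quadratic term on expansion. We run the extragradient method [Kor76, Nem04], but multiply the iterate by $7/6$ in each step. A persistent shortfall would then make a bounded potential grow geometrically.

The lower bound reveals one layer of hidden information per round, as in [BS18, LLV20], and its smoothing step adapts the symmetry-gap method [FMV11, Von13]. The hard instance is new. Theorem 4 uses the extreme-point technique of [BF18].

## 2. A smooth extension

Let $\mathcal E=\{(i,s):1\le i\le n,\ 1\le s\le k_i\}$. For $e=(i,s)$ put
$$\Delta_e(z)=f(s,z_{-i})-f(s-1,z_{-i}).$$
This does not depend on $z_i$, and by submodularity it is nonincreasing in $z$. Let
$$P=\{x\in[0,1]^{\mathcal E}:x_{i,1}\ge\dots\ge x_{i,k_i}\text{ for all }i\}.$$
For $x\in P$, let $R(x)\in\Lambda$ have independent coordinates with $\Pr[R_i(x)\ge s]=x_{i,s}$. If $x\le y$, common uniform thresholds give a coupling with $R(x)\le R(y)$.

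Define the polynomial $G(x)=\mathbb Ef(R(x))$. Since $f(z)=f(0,z_{-i})+\sum_{s\le z_i}\Delta_{(i,s)}(z)$, we have
$$\partial_eG(x)=\mathbb E\,\Delta_e(R(x)).$$
The same formula applied to $\Delta_e$ shows that all second partials of $G$ are nonpositive on $P$. Hence $\nabla G$ is order-reversing, and $G$ is concave on every segment with comparable endpoints.

The $0/1$ vectors in $P$ correspond to the points of $\Lambda$. Let $o\in P$ correspond to an optimum.

Fix $\tau=2^{-J}\le1/4$, with $J$ an integer, and put
$$H(x)=G(\tau\mathbf 1+(1-2\tau)x).$$
The second partials of $H$ are also nonpositive on $P$, and
$$(1-2\tau)G(x)\le H(x)\le \mathrm{OPT}.\tag{1}$$
For the first inequality, let $a=(1-2\tau)/(1-\tau)$. Concavity on the segments $[ax,\mathbf 1]$ and $[\mathbf 0,x]$, together with $G\ge0$, gives $H(x)\ge(1-\tau)G(ax)\ge(1-\tau)aG(x)$.

## 3. A vector field with a quadratic surplus

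Let $K=2P-\mathbf 1\subseteq[-1,1]^{\mathcal E}$ and $u^*=2o-\mathbf 1$. For $u\in K$ put
$$x=x(u)=\tfrac12\mathbf 1+\tfrac14u\ \in\ P\cap[\tfrac14,\tfrac34]^{\mathcal E}.$$
With products of vectors taken coordinate-wise, define
$$A(u)=\int_0^1\nabla H(tx)\,dt,\qquad B(u)=-\int_0^1\nabla H(\mathbf 1-t(\mathbf 1-x))\,dt,$$
$$\varphi(u)=A(u)+B(u),\qquad v(u)=(\mathbf 1-x)A(u)-xB(u),\qquad \omega=\varphi(\mathbf 0).$$
For $w\ge0$ write $\|h\|_w^2=\sum_ew_eh_e^2$. The quantity we want to make small is
$$D(u)=2H(o)+H(\mathbf 0)+H(\mathbf 1)-4H(x(u)).$$

**Lemma 5.** For all $u,u'\in K$ and $h\in\mathbb R^{\mathcal E}$:

(a) $\omega\ge0$, $\ \|\omega\|_1\le4\,\mathrm{OPT}$, and $\frac23\omega\le\varphi(u)\le2\omega$.

(b) $D(u)\le\langle v(u),u^*-u\rangle-\frac16\|u\|_\omega^2$.

(c) $\langle v(u')-v(u),h\rangle\le\|u'-u\|_\omega^2+\|h\|_\omega^2$.

*Proof.* Integrating along the two segments gives
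$$H(x)-H(\mathbf 0)=\langle x,A\rangle,\qquad H(x)-H(\mathbf 1)=\langle\mathbf 1-x,B\rangle.\tag{2}$$

(a) Let $\psi^H(t)=\nabla H(t\mathbf 1)-\nabla H((1-t)\mathbf 1)$. It is nonnegative for $t\le1/2$, and $\omega=2\int_0^{1/2}\psi^H$. Adding the equations (2) at $u=\mathbf 0$ gives $\|\omega\|_1\le4\,\mathrm{OPT}$.

The integrand $\nabla H(tx)-\nabla H(\mathbf 1-t(\mathbf 1-x))$ of $\varphi(u)$ is nonnegative and lies between $\psi^H(3t/4)$ and $\psi^H(t/4)$. Therefore
$$\tfrac23\omega=\int_0^{2/3}\psi^H(3t/4)\,dt\le\varphi(u)\le\int_0^1\psi^H(t/4)\,dt\le2\omega .$$

(b) We have $tx\le tx+(1-t)o\le\mathbf 1-t(\mathbf 1-x)$. So the average of $\nabla H$ on the segment from $o$ to $x$ lies between $-B$ and $A$. Since $o_e-x_e=o_e(1-x_e)-(1-o_e)x_e$, it follows that
$$H(o)-H(x)\le\sum_e\big[o_e(1-x_e)A_e+(1-o_e)x_eB_e\big].$$
Combining this with (2) shows that $D(u)$ is at most the sum over $e$ of
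$$\begin{aligned}&2o_e(1-x_e)A_e+2(1-o_e)x_eB_e-x_eA_e-(1-x_e)B_e\\&\qquad=\big((1-x_e)A_e-x_eB_e\big)(2o_e-1-u_e)-\tfrac14(A_e+B_e)u_e^2 .\end{aligned}\tag{3}$$
To check this identity, substitute $x_e=\frac12+\frac14u_e$ and compare the coefficients of $A_e$ and $B_e$. Now use $\varphi(u)\ge\frac23\omega$.

(c) The matrices
$$M=-\int_0^1t\,\nabla^2H(tx)\,dt,\qquad M'=-\int_0^1t\,\nabla^2H(\mathbf 1-t(\mathbf 1-x))\,dt$$
are symmetric and entrywise nonnegative. Integration by parts gives
$$Mx=A-\nabla H(x),\qquad M'(\mathbf 1-x)=B+\nabla H(x).$$
All entries of $x$ and $\mathbf 1-x$ are at least $1/4$, so $(M+M')\mathbf 1\le4\varphi$. The Jacobian of $v$ with respect to $u$ is
$$\nabla v=-\tfrac14\big[\operatorname{diag}(\varphi)+\operatorname{diag}(\mathbf 1-x)M+\operatorname{diag}(x)M'\big].$$
Its entries are bounded in absolute value by those of the symmetric matrix $S=\frac14\operatorname{diag}(\varphi)+\frac3{16}(M+M')$, and $S\mathbf 1\le\varphi\le2\omega$. Thus, at every point of $K$ and for every $h'$,
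$$\langle h,(\nabla v)h'\rangle\le\sum_{e,e'}S_{ee'}\frac{h_e^2+(h'_{e'})^2}2\le\|h\|_\omega^2+\|h'\|_\omega^2 .$$
Take $h'=u'-u$ and integrate from $u$ to $u'$. ∎

## 4. The expanding iteration

The algorithm uses estimates of $\omega$ and $v$, which are constructed in Section 5. Given an estimate $w\ge0$ of $\omega$, let $\operatorname{Step}(c,g)$ be any maximizer over $y\in K$ of
$$\langle g,y\rangle-\big\|y-\tfrac76c\big\|_w^2 .$$
This is a separable concave quadratic program with chain constraints. Solving it needs no queries.

**Algorithm.**

1. Compute $w$ and set $c_0=\mathbf 0$.
2. For $j=0,\dots,T-1$:
   - compute an estimate $g_j$ of $v(c_j)$, and set $u_j=\operatorname{Step}(c_j,g_j)$;
   - compute an estimate $g_j'$ of $v(u_j)$, and set $c_{j+1}=\operatorname{Step}(c_j,g_j')$.
3. Choose $j\in\{0,\dots,T-1\}$ with probability $p_j$ proportional to $(6/7)^j$. Return a sample of $R(\tau\mathbf 1+(1-2\tau)x(u_j))$.

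**Lemma 6.** Let $\mathrm{err}_j=9\|w-\omega\|_1+2\|g_j-v(c_j)\|_1+4\|g'_j-v(u_j)\|_1$. Then
$$\sum_jp_jD(u_j)\le(6/7)^{T-1}\|w\|_1+\sum_jp_j\,\mathrm{err}_j .$$

*Proof.* Define the potential $Y(c)=\|u^*\|_w^2-\|u^*-c\|_w^2$. Then $Y(\mathbf 0)=0$ and $Y\le\|w\|_1$.

Fix $j$, drop the index, and write $c^+=c_{j+1}$. Up to an additive constant, the objective of $\operatorname{Step}(c,g)$ is
$$\Psi_g(y)=\langle g,y\rangle+\tfrac16\|y\|_w^2-\tfrac76\|y-c\|_w^2 .$$
Its quadratic part is $-\|y\|_w^2$. First-order optimality on the convex set $K$ therefore gives
$$\Psi_g(u)\ge\Psi_g(c^+)+\|c^+-u\|_w^2,\qquad \Psi_{g'}(c^+)\ge\Psi_{g'}(u^*)+\|u^*-c^+\|_w^2 .$$
Adding these and rearranging,
$$\begin{aligned}\langle g',u^*-u\rangle-\tfrac16\|u\|_w^2\le{}&Y(c^+)-\tfrac76Y(c)+\langle g'-g,c^+-u\rangle\\&-\tfrac76\|u-c\|_w^2-\|c^+-u\|_w^2 .\end{aligned}$$
Since $K\subseteq[-1,1]^{\mathcal E}$, Lemma 5(b) gives
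$$D(u)\le\langle g',u^*-u\rangle-\tfrac16\|u\|_w^2+2\|g'-v(u)\|_1+\|w-\omega\|_1,$$
and Lemma 5(c) gives
$$\begin{aligned}\langle g'-g,c^+-u\rangle\le{}&\|u-c\|_w^2+\|c^+-u\|_w^2+8\|w-\omega\|_1\\&+2\|g-v(c)\|_1+2\|g'-v(u)\|_1 .\end{aligned}$$
The last three displays imply
$$D(u_j)\le Y(c_{j+1})-\tfrac76Y(c_j)+\mathrm{err}_j .$$
Multiply by $(6/7)^j$ and sum over $j$. The potential terms telescope to $(6/7)^{T-1}Y(c_T)\le(6/7)^{T-1}\|w\|_1$. Finally, divide by $\sum_j(6/7)^j\ge1$. ∎

## 5. Estimating the field in one round

We show that a number of samples independent of $N$ suffices. For $0\le t\le1/2$ put $\psi(t)=\nabla G(t\mathbf 1)-\nabla G((1-t)\mathbf 1)$. This is nonnegative and nonincreasing in $t$. For $b\le1/2$,
$$\sum_e\int_0^b\psi_e(t)\,dt=G(b\mathbf 1)-G(\mathbf 0)+G((1-b)\mathbf 1)-G(\mathbf 1)\le2\,\mathrm{OPT}.\tag{4}$$

**Lemma 7.** Let $0<b\le1/4$, let $y\in P\cap[2b,1-2b]^{\mathcal E}$, and put $\bar\Delta_e=\partial_eG(\frac12\mathbf 1)$. Then
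$$\Big(\mathbb E\big(\Delta_e(R(y))-\bar\Delta_e\big)^2\Big)^{1/2}\le2\psi_e(b).$$

*Proof.* Let $h_+$ and $h_-$ be the positive and negative parts of $\Delta_e-\bar\Delta_e$. The first is nonincreasing and the second is nondecreasing.

Let $X,X'$ be independent copies of $R(b\mathbf 1)$. Their join has the law of $R((2b-b^2)\mathbf 1)$, which is stochastically below $R(y)$. Hence
$$\mathbb E\,h_+(R(y))^2\le\mathbb E\,h_+(X\vee X')^2\le\mathbb E\,h_+(X)h_+(X')=(\mathbb E\,h_+(X))^2 .$$
Let $U=R((1-b)\mathbf 1)$. The same argument with meets gives $\mathbb E\,h_-(R(y))^2\le(\mathbb E\,h_-(U))^2$. It therefore suffices to bound $\mathbb E\,h_+(X)+\mathbb E\,h_-(U)$.

Couple $X\le Z\le U$, where $Z=R(\frac12\mathbf 1)$. Then
$$h_+(X)+h_-(U)\le\Delta_e(X)-\Delta_e(U)+|\Delta_e(Z)-\bar\Delta_e| .$$
The difference $\Delta_e(X)-\Delta_e(U)$ has mean $\psi_e(b)$. For an independent copy $Z'$ of $Z$,
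$$\mathbb E|\Delta_e(Z)-\bar\Delta_e|\le\mathbb E|\Delta_e(Z)-\Delta_e(Z')|\le\mathbb E\big[\Delta_e(Z\wedge Z')-\Delta_e(Z\vee Z')\big]=\psi_e(\tfrac14).$$
This is at most $\psi_e(b)$. ∎

**Lemma 8.** For $u\in K$ and an integer $m\ge1$, one round of $O(NmJ)$ queries gives estimates of $A(u)$ and $B(u)$, each with expected $\ell_1$ error at most $128\,\mathrm{OPT}/\sqrt m$.

*Proof.* Both $A$ and $-B$ have the form $(1-2\tau)\int_0^1\nabla G(y(t))\,dt$ for an explicit path $y(t)\in P$. Every coordinate of $y(t)$ lies in $[\tau+t/8,\ 1-\tau-t/8]$.

Split $[0,1]$ into $I_0=[0,\tau]$ and $I_l=[2^{l-1}\tau,2^l\tau]$ for $1\le l\le J$. For each $l$, take $m$ independent samples of the vector $(\Delta_e(R(y(t))))_e$, with $t$ uniform in $I_l$. Each sample costs at most $2N$ queries. The sum of the sample means, weighted by $(1-2\tau)|I_l|$, is an unbiased estimate.

For $t\in I_l$, Lemma 7 applies with $b=|I_l|/16$. Since $\bar\Delta_e$ does not depend on $t$, coordinate $e$ of a sample has standard deviation at most $2\psi_e(|I_l|/16)$. Also $t\le2|I_l|$ on $I_l$. So the expected absolute error in coordinate $e$ is at most
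$$\frac2{\sqrt m}\sum_l|I_l|\,\psi_e(|I_l|/16)\le\frac2{\sqrt m}\int_0^1\psi_e(t/32)\,dt=\frac{64}{\sqrt m}\int_0^{1/32}\psi_e(t)\,dt .$$
Sum over $e$ and apply (4). ∎

**Proof of Theorem 1.** Choose $\tau\in(\varepsilon/16,\varepsilon/8]$, put $\delta=\varepsilon/15$ and $m=\lceil(256/\delta)^2\rceil$, and let $T$ be least with $5(6/7)^{T-1}\le\varepsilon$.

From the estimates $\hat A,\hat B$ of Lemma 8, estimate $v$ by $(\mathbf 1-x)\hat A-x\hat B$. Let $w$ be the positive part of $\hat A+\hat B$ at $u=\mathbf 0$. Use fresh samples each time. Conditionally on the past, every estimate then has expected $\ell_1$ error at most $\delta\,\mathrm{OPT}$.

By Lemma 5(a), $\mathbb E\|w\|_1\le5\,\mathrm{OPT}$. Lemma 6 now gives $\mathbb E\sum_jp_jD(u_j)\le2\varepsilon\,\mathrm{OPT}$. By the definition of $D$ and by (1), the output $z$ satisfies
$$\begin{aligned}4\,\mathbb Ef(z)&\ge2H(o)+H(\mathbf 0)+H(\mathbf 1)-2\varepsilon\,\mathrm{OPT}\\&\ge2\,\mathrm{OPT}+f(\bot)+f(\top)-(8\tau+2\varepsilon)\mathrm{OPT}.\end{aligned}$$
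Since $8\tau\le\varepsilon$, this is the claimed guarantee. There are $2T+1$ rounds, each with $O(N\varepsilon^{-2}\log(1/\varepsilon))$ queries. ∎

## 6. Removing the loss in the ratio

**Proof of Theorem 2.** In one round, query $f(s,\bot_{-i})$ and $f(s,\top_{-i})$ for all $i$ and $s$. Fix $i$ and $a$ that maximize $\beta=f(a,\bot_{-i})$. Nonnegativity and submodularity give $f(y\vee z)\le f(y)+f(z)$, so $\mathrm{OPT}\le n\beta$.

Let $b$ be the largest value with $f(b,\top_{-i})\ge\beta/4$, if there is one. Apply Theorem 1 with $\varepsilon=1/(32n)$ to the grid $\Lambda^+=\{z:z_i\ge a\}$ and, if $b$ exists, to $\Lambda^-=\{z:z_i\le b\}$. Return the better output. Let $z^*$ be an optimum of $f$.

*Case 1: $f(z_i^*,\top_{-i})\ge\beta/4$.* Then $b$ exists and $z^*\in\Lambda^-$. The top of $\Lambda^-$ has value at least $\beta/4$. So the run on $\Lambda^-$ has expected value at least $(\frac12-\varepsilon)\mathrm{OPT}+\beta/16$.

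*Case 2: $f(z_i^*,\top_{-i})<\beta/4$.* Either $z^*\in\Lambda^+$, or $z_i^*<a$ and submodularity gives
$$f(z^*)-f(a,z^*_{-i})\le f(z_i^*,\top_{-i})-f(a,\top_{-i})\le\beta/4 .$$
So the maximum on $\Lambda^+$ is at least $\mathrm{OPT}-\beta/4$. The bottom of $\Lambda^+$ has value $\beta$. Hence the run on $\Lambda^+$ has expected value at least $(\frac12-\varepsilon)\mathrm{OPT}+\beta/8$.

In both cases, $\beta\ge\mathrm{OPT}/n$ completes the proof. ∎

## 7. The lower bound

Each of the $n$ variables receives a hidden type, which is a string of bits. Each round reveals at most one further bit of every type. The last bit identifies a good solution, and ratio $1/2$ is out of reach without it. Notation in this section is independent of the preceding sections.

### 7.1 A weighted graph on types

Fix $r\ge1$. Put $d=r+1$, $L=r+2$ and $\Omega=\{\pm1\}^L$. Draw a pair $(s,t)\in\Omega^2$ from the symmetric distribution
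$$\pi(s,t)=\frac1Z\,\mathbb 1[s_L\ne t_L]\,\exp\Big(\sum_{l=1}^d\big(3s_lt_l-s_lt_{l+1}-s_{l+1}t_l\big)\Big).$$
The normalizing constant satisfies $Z\le2\cdot4^de^{5d}$, so $\lambda:=2/Z\ge e^{-7d}$.

Let $\mu$ be the marginal law of $s$; it has full support. Give $\mathbb R^\Omega$ the inner product and norm of $L^2(\mu)$. Let $V_l$ be the subspace of functions of the first $l$ bits, and let $\Pi_l$ be conditional expectation onto $V_l$. Define the self-adjoint operator $W$ by $(Wx)(s)=\mathbb E[x(t)\mid s]$.

**Lemma 9.**

(a) $WV_l\subseteq V_{l+1}$ for $1\le l\le d$.

(b) $\langle\xi,W\xi\rangle\ge\lambda\|\xi\|_\infty^2$ for all $\xi\in V_d$.

(c) $\gamma:=\frac12\mathbb E[(s_1-t_1)s_L]\ge e^{-9d}$.

*Proof.* (a) Given $s$, the bit $t_L$ is fixed and the exponent is affine in $t_1,\dots,t_d$. The coefficient of $t_l$ is $3s_l-s_{l-1}-s_{l+1}$, with $s_0=0$. So these bits are conditionally independent, and the law of $t_1,\dots,t_l$ depends only on $s_1,\dots,s_{l+1}$.

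(b) Summing over $s_L=-t_L$ produces the factor
$$2\cosh(s_d-t_d)=2e^{\kappa(1-s_dt_d)},\qquad \kappa=\tfrac12\ln\cosh2\in(0,1).$$
Thus the joint law of the two length-$d$ prefixes $a,b$ is
$$\lambda e^\kappa\exp(a^{\mathsf T}Jb)\exp(a^{\mathsf T}b),$$
where $J$ is tridiagonal, with diagonal $(2,\dots,2,2-\kappa)$ and adjacent entries $-1$.

The matrix $J$ is diagonally dominant, hence positive semidefinite. By the Schur product theorem and the exponential series, $E_1=(\exp(a^{\mathsf T}Jb))_{a,b}$ is positive semidefinite. Its diagonal entries are at least $1$.

The matrix $E_2=(\exp(a^{\mathsf T}b))_{a,b}$ is a tensor power of a $2\times2$ matrix with eigenvalues $e\pm e^{-1}>1$. So $E_2\succeq I$. Applying the Schur product theorem again, the entrywise product satisfies $E_1\circ E_2\succeq E_1\circ I\succeq I$. Therefore $\langle\xi,W\xi\rangle\ge\lambda\sum_a\xi(a)^2$.

(c) Change variables to $s_1$, $\sigma_l=s_lt_l$ and $b_l=s_ls_{l+1}$ for $l\le d$, and put $\sigma_L=-1$. The exponent becomes $\sum_l(3\sigma_l-(\sigma_l+\sigma_{l+1})b_l)$, and
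$$\tfrac12(s_1-t_1)s_L=\mathbb 1[\sigma_1=-1]\prod_{l=1}^db_l .$$
Summing over $b_l$ gives the factor $-2\sinh(\sigma_l+\sigma_{l+1})$, which vanishes unless $\sigma_l=\sigma_{l+1}$. So only $\sigma\equiv-1$ contributes, and
$$\gamma=\lambda(2e^{-3}\sinh2)^d\ge\lambda e^{-2d}.\qquad∎$$

Put $\theta=\lambda\gamma/2$ and $\Gamma=\theta\gamma$. Clearly $\gamma\le1$, and (b) with $\xi=1$ gives $\lambda\le1$. Hence $\theta\le1/2$ and $\frac12e^{-25d}\le\Gamma\le1$. Define the directed-cut polynomial
$$Q(x)=\mathbb E\big[(2+\theta(s_1-t_1))\,x(s)(1-x(t))\big],\qquad x\in\mathbb R^\Omega .$$
It is nonnegative on $[0,1]^\Omega$, and all its second partials are nonpositive. By the symmetry of $\pi$,
$$Q(x)=2\langle1,x\rangle+\theta\langle\ell,x\rangle-2\langle x,Wx\rangle,\qquad \ell(s)=\mathbb E[s_1-t_1\mid s].\tag{5}$$
Here $\ell\in V_2$, $\|\ell\|_\infty\le2$ and $\langle\ell,1\rangle=0$.

Let $x^*(s)=(1+s_L)/2$. On the support of $\pi$ we have $x^*(s)(1-x^*(t))=x^*(s)$. Hence
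$$Q(x^*)=1+\Gamma.\tag{6}$$
For $x=\frac12+\xi\in V_d$, Lemma 9(b) gives
$$Q(x)=\tfrac12+\theta\langle\ell,\xi\rangle-2\langle\xi,W\xi\rangle\le\tfrac12+2\theta\|\xi\|_\infty-2\lambda\|\xi\|_\infty^2\le\frac12+\frac{\theta^2}{2\lambda}=\frac12+\frac\Gamma4 .\tag{7}$$

### 7.2 Hiding the later bits

**Lemma 10.** For every $\eta>0$ there are $\rho>0$ and a smooth $\tilde Q:\mathbb R^\Omega\to\mathbb R$ such that:

(a) all second partials of $\tilde Q$ are nonpositive;

(b) $|\tilde Q-Q|\le\eta$ on $[0,2]^\Omega$;

(c) if $1\le j\le r$ and $\|x-\Pi_jx\|\le\rho$, then $\tilde Q(x)=\tilde Q(\Pi_{j+1}x)$.

*Proof.* For $2\le m\le L$ put $y_m=(\Pi_m-\Pi_{m-1})x$. For $1\le l\le r$ put
$$a_l=\|x-\Pi_lx\|,\qquad q_l(x)=Q(\Pi_{l+2}x)-Q(\Pi_{l+1}x).$$
Then $a_l^2=\sum_{m>l}\|y_m\|^2$ and $Q=Q\circ\Pi_2+\sum_lq_l$.

The vector $y_{l+2}$ is orthogonal to $V_{l+1}$, which contains $1$, $\ell$ and $W\Pi_lx$. So (5) gives
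$$q_l=-2\langle y_{l+2},Wy_{l+2}\rangle-4\langle y_{l+1},Wy_{l+2}\rangle .$$
In particular, $q_l=O(a_l^2)$ and $\nabla q_l=O(a_l)$. Throughout this proof, implied constants depend only on $r$.

Fix a smooth nondecreasing function $S$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. For a small $\alpha\in(0,1)$, define
$$\rho^2=\alpha e^{-1/\alpha},\qquad h(z)=z\,S(z/\rho^2-1),\qquad \chi(z)=S\big(\alpha\ln(z/\rho^2)\big),$$
with $\chi(0)=0$. Both functions are smooth on $[0,\infty)$ and vanish on $[0,\rho^2]$. Moreover:

- $z-2\rho^2\le h(z)\le z$, and $h'(z)$ and $zh''(z)$ are $O(1)$;
- $\chi(z)=1$ for $z\ge\alpha$, and $z\chi'(z)$ and $z^2\chi''(z)$ are $O(\alpha)$.

Set
$$N_l=\sum_{m>l}h(\|y_m\|^2),\qquad\chi_l=\chi(N_l),\qquad Q_0=Q\circ\Pi_2+\sum_{l=1}^r\chi_lq_l .$$

(a) We have $\nabla N_l=O(a_l)$ and $\nabla^2N_l=O(1)$. The derivatives of $\chi_l$ vanish unless $N_l\ge\rho^2$, and in that case $a_l^2\le(2L+1)N_l$. The chain rule then gives $\nabla\chi_l=O(\alpha/a_l)$ and $\nabla^2\chi_l=O(\alpha/a_l^2)$. Hence, everywhere,
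$$\nabla^2(\chi_lq_l)=\chi_l\nabla^2q_l+O(\alpha).$$
Put $\chi_0=1$ and $\chi_{r+1}=0$. Then $\chi_0\ge\chi_1\ge\dots\ge\chi_{r+1}$, and
$$\nabla^2Q_0=\sum_{l=0}^r(\chi_l-\chi_{l+1})\,\nabla^2(Q\circ\Pi_{l+2})+O(\alpha).$$
Each $\Pi_l$ has nonnegative entries, so the sum is entrywise nonpositive. The Hessian of $\langle1,x\rangle^2$ has the positive entries $2\mu(s)\mu(t)$. Therefore
$$\tilde Q(x)=Q_0(x)-C\alpha\langle1,x\rangle^2$$
satisfies (a) for a large enough $C$ depending only on $r$.

(b) If $\chi_l<1$, then $N_l<\alpha$, so $a_l^2\le(2L+1)\alpha$ and $q_l=O(\alpha)$. Thus $\tilde Q-Q=O(\alpha)$ on $[0,2]^\Omega$. Take $\alpha$ small enough.

(c) Suppose $a_j\le\rho$, and compare $x$ with $\Pi_{j+1}x$. At both points $h(\|y_m\|^2)=0$ for all $m>j$. So each $\chi_l$ has the same value at both points, and $\chi_l=0$ for $l\ge j$. The remaining quantities are $Q(\Pi_2x)$, $\langle1,x\rangle$ and $q_l(x)$ for $l<j$. All of them depend only on $\Pi_{j+1}x$. ∎

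### 7.3 Proof of Theorem 3

Apply Lemma 10 with $\eta=\Gamma/32$. Choose $0<\zeta\le\min(\rho,1)$ so that $|Q(x)-Q(x')|\le\eta$ whenever $x,x'\in[0,2]^\Omega$ and $\|x-x'\|_\infty\le\zeta$.

**The instance.** Draw types $s^1,\dots,s^n$ independently from $\mu$. For $p\in[0,1]^n$ define
$$X(p)(s)=\frac1{n\mu(s)}\sum_{i:\,s^i=s}p_i,\qquad F(p)=\tilde Q(X(p))+2\eta .$$
The map $X$ is linear with nonnegative coefficients, so $F$ is smooth and DR-submodular.

Call the types *balanced* if $\|X(\mathbf 1)-1\|_\infty\le\zeta$. Call $p$ *$j$-typical* if $\|X(p)-\Pi_jX(p)\|_\infty\le\zeta$. For balanced types, every $X(p)$ lies in $[0,1+\zeta]^\Omega$, and consequently:

- $F$ is nonnegative and bounded by a constant depending only on $r$;
- by (6), the $0/1$ vector with $p_i=x^*(s^i)$ has $F(p)\ge1+\Gamma$;
- by (7), every $d$-typical $p$ has $F(p)\le\frac12+\frac\Gamma4+4\eta=\frac12+\frac{3\Gamma}8$.

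**Concentration.** Put $c=\zeta^2\min_s\mu(s)^2$. Suppose $p$ is determined by the first $j$ bits of all the types, and condition on these bits. Then $X(p)(s)$ is a sum of $n$ independent terms in $[0,1/(n\mu(s))]$. Its mean is
$$\frac1{n\,\mu(s_{\le j})}\sum_{i:\,s^i_{\le j}=s_{\le j}}p_i=(\Pi_jX(p))(s),$$
where $\mu(s_{\le j})$ is the probability of the prefix. Hoeffding's inequality gives
$$\Pr[p\text{ is not }j\text{-typical}]\le2^{L+1}e^{-2cn}.\tag{8}$$
The same bound holds for the probability that the types are not balanced.

**One bit per round.** Fix the algorithm's random choices. Consider an *ideal run*, in which a query $p$ in round $j$ receives the answer $\tilde Q(\Pi_{j+1}X(p))+2\eta$. If the algorithm is undefined on some sequence of answers, extend it arbitrarily within its budgets.

The ideal answer depends only on $p$ and the first $j+1$ bits of the types. By induction, the queries of round $j$ depend only on the first $j$ bits, and the output depends only on the first $r+1=d$ bits.

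By (8) and a union bound, the following all hold with probability $1-o(1)$: the types are balanced, every query in each round $j$ is $j$-typical, and the output is $d$-typical. On this event, Lemma 10(c) shows that every ideal answer equals the true value of $F$. The true run then coincides with the ideal run.

**Conclusion.** Average over the algorithm's random choices. For large $n$, the true output $p$ satisfies
$$\mathbb E[F(p)\mid\text{balanced}]\le\frac12+\frac{3\Gamma}8+o(1)\le\frac12+\frac{2\Gamma}5\le\Big(\frac12-\frac\Gamma{20}\Big)(1+\Gamma).$$
Some fixed balanced choice of types therefore satisfies the same bound. Finally, $\Gamma/20\ge e^{-25d}/40\ge e^{-30d}$, because $d\ge2$. ∎

In particular, ratio $1/2-\varepsilon$ with $e^{o(n)}$ queries requires at least $\frac1{30}\ln(1/\varepsilon)-1$ rounds.

## 8. A deterministic algorithm

**Proof of Theorem 4.** We maintain an explicit distribution over prefixes $p=(z_1,\dots,z_{i-1})$, starting from the empty prefix. Let $X_p$, $Y_p$ and $O_p$ be the completions of $p$ by the coordinates of $\bot$, of $\top$ and of a fixed optimum $z^*$. The potential
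$$\mathbb E\big[f(X_p)+f(Y_p)+2f(O_p)\big]$$
is initially at least $2\,\mathrm{OPT}$. After all $n$ coordinates it equals $4\,\mathbb Ef(p)$. It suffices to keep the potential from decreasing and to return the best point in the final support.

At coordinate $i$, for each $p$ in the support, query
$$A_s=\Delta_{(i,s)}(X_p),\qquad B_s=-\Delta_{(i,s)}(Y_p)\qquad(1\le s\le k_i).$$
Submodularity gives $-B_s\le\Delta_{(i,s)}(O_p)\le A_s$. If $z_i^*=c$, then extending $p$ by the value $y$ changes its potential by at least
$$V_p(y,c)=\sum_{s\le y}A_s+\sum_{s>y}B_s-2\sum_{y<s\le c}A_s-2\sum_{c<s\le y}B_s .$$

As in the coordinate game of [NRW18], there is a distribution of $y$ with $\mathbb EV_p(y,c)\ge0$ for every $c$. To see this, let $\Pr[y\ge s]=x_s=\frac12+\frac14u_s$, where $u$ maximizes
$$\sum_s\Big(\tfrac12(A_s-B_s)u_s-\tfrac18(A_s+B_s)u_s^2\Big)\quad\text{subject to}\quad1\ge u_1\ge\dots\ge u_{k_i}\ge-1 .$$
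The gradient of this objective has entries $(1-x_s)A_s-x_sB_s$. With $o_s=\mathbb 1[s\le c]$, the quantity $-\mathbb EV_p(y,c)$ is the sum over $s$ of the expression (3). On the right side of (3), the first terms have nonpositive sum by first-order optimality. The second terms are nonpositive because $A_s+B_s\ge0$.

Consequently, the following system in variables $\lambda_{p,y}\ge0$ is feasible:
$$\sum_y\lambda_{p,y}=\Pr[p]\quad\text{for all }p,\qquad\sum_{p,y}\lambda_{p,y}V_p(y,c)\ge0\quad\text{for }c=0,\dots,k_i .$$
Take a vertex of this polytope as the next distribution. The potential does not decrease. A vertex has no more nonzero variables than there are displayed constraints, so the support grows by at most $k_i+1$. The support therefore never exceeds $2N+1$ points, and the total number of queries is $O(N^2)$. ∎
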